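# Maps that take lines to circles, in all dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $f$ be a continuous, nowhere locally constant map from a domain in $\mathbb{RP}^n$ to $S^m$ that takes line segments into circles. We prove that, unless its image lies in one circle, $f$ is a central projection or a quadratic map. We then determine exactly the dimensions $n=m$ in which every injective such map is a central projection, and we list the injective maps explicitly for all $n\le 9$. Octonionic Hopf fibrations appear in dimensions 7 and 8.

## 1. Results

Throughout, $n,m\ge2$, and a *domain* is a nonempty connected open set. We regard $S^m$ as the set of null lines in Minkowski space $E=\mathbb R^{m+1,1}$. A map $f$ from a domain $U\subset\mathbb{RP}^n$ to $S^m$ *takes lines to circles* if the image of every line segment in $U$ lies in a round circle. There are two basic kinds of continuous examples.

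* $f$ is **classical** if there are a vector $c\in E\setminus 0$ and a linear map $L:\mathbb R^{n+1}\to E$, with image not contained in $\mathbb Rc$, such that $f([v])\subset\operatorname{span}(c,Lv)$ whenever $Lv\notin\mathbb Rc$. Thus $f$ is a projective map followed by projection to the sphere from the point $[c]$.
* $f$ is **quadratic** if there is a nonzero homogeneous quadratic map $Q:\mathbb R^{n+1}\to E$ with $\langle Q,Q\rangle\equiv0$ such that $f([v])=[Q(v)]$ whenever $Q(v)\neq0$.

In both cases the image of a generic segment spans a subspace of $E$ of dimension at most 3. By continuity this holds for every segment, so $f$ takes lines to circles.

### Previous results

Khovanskii [Kh] for $n=m=2$, and Izadi [Iz] for $n=m=3$, proved that every diffeomorphism taking lines to circles is classical. Timorin [T4] proved that for $n=m=4$ the only other diffeomorphisms are restrictions of quaternionic Hopf fibrations.

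The problem of describing all smooth or continuous such maps in arbitrary dimensions is posed in [T2]. For sufficiently smooth maps with $n=m=2$, the trichotomy of Theorem A is proved on a smaller open set in [T5]; see also [PT]. In higher dimensions, [T1, T2, T3] describe the circles corresponding to the lines through *one* point. In particular, for an analytic germ of rank at least 2, these circles agree with those of some quadratic map [T3]. This does not determine the map. I know of no earlier classification in any dimension $n=m\ge5$.

### New results

**Theorem A.** *Let $U\subset\mathbb{RP}^n$ be a domain. Let $f:U\to S^m$ be a continuous map that takes lines to circles and is not constant on any nonempty open set. Then $f(U)$ lies in a circle, or $f$ is classical, or $f$ is quadratic.*

No differentiability is assumed, and the conclusion holds on all of $U$. The hypothesis on open sets cannot simply be dropped. The map equal to $(1,x)/t$ for $t>0$ and to $\infty$ for $t\le0$ takes lines to circles, and two unrelated maps of this type can be glued on a U-shaped domain.

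Let $\rho$ be the Hurwitz–Radon function: $\rho(2^{4a+b}\cdot\text{odd})=8a+2^b$ for $0\le b\le3$. Call $n$ **rigid** if every injective continuous map from a domain in $\mathbb{RP}^n$ to $S^n$ that takes lines to circles is classical.

**Theorem B.** *The dimension $n$ fails to be rigid if and only if $n=k+M$ for integers $M\geq 1$ and $2\le k\le\rho(M)$.*

In particular, the rigid dimensions below 273 are
$$2,\ 3,\ 5,\ 9,\ 17,\ 33,\ 49,\ 65,\ \dots,\ 257.$$
Every $2^j+1$ is rigid, every rigid $n>9$ is congruent to $1$ modulo $16$, and $273$ is not rigid. The remaining dimensions $n\le9$ are covered by the next theorem.

**Theorem C.** *Let $n\in\{4,6,7,8\}$, and let $f$ be a non-classical injective continuous map from a domain in $\mathbb{RP}^n$ to $S^n$ that takes lines to circles. In suitable Möbius coordinates $S^n=\mathbb R^n\cup\infty$,*
$$f([v])=\alpha(v)^{-1}\beta(v),$$
*where $\alpha,\beta$ are real-linear maps on $\mathbb R^{n+1}$ with values as follows.*

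| $n$ | $\alpha$ | $\beta$ | condition |
|---|---|---|---|
| 4 | $\mathbb H$ | $\mathbb H$ | |
| 6 | $\mathbb C$ | $\mathbb C^3$ | |
| 7 | $\mathbb O$ | $\mathbb O$ | $\langle\alpha,\beta\rangle\equiv0$, and $\mathbb R^7=\operatorname{Im}\mathbb O$ |
| 8 (first type) | $\mathbb O$ | $\mathbb O$ | |
| 8 (second type) | $\mathbb H$ | $\mathbb H^2$ | |

Conversely, all these maps are quadratic, so they take lines to circles. The case $n=4$ is the theorem of [T4], extended to homeomorphisms. The proofs below do not use the earlier classifications.

## 2. Smooth maps

In Sections 2–4, $f$ satisfies the hypotheses of Theorem A, and $F$ is a continuous lift of $f$ to the null cone, smooth when $f$ is smooth. A *ball* is an open ball in an affine chart that is contained in $U$.

A chord $\ell$ of a ball is *active* if $f$ is not constant on it. Any three distinct points of $S^m$ are linearly independent. Hence for an active chord the space
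$$\Pi(\ell)=\operatorname{span}F(\ell)$$
has dimension 3, and it is spanned by the values of $F$ at any three points with distinct images. Being active is an open condition, and $\Pi(\ell)$ depends continuously on $\ell$.

Subscripts $u,v$ denote derivatives along constant vectors. We use the following elementary fact.

> **(∗)** If $A$ is a linear map of rank at least 2 and $P$ is a polynomial map with $P\wedge A\equiv0$, then $P=bA$ for a polynomial $b$.

Indeed, the denominator of the rational function $b$ divides two independent linear forms.

**Lemma 1.** *Let $f$ be smooth of rank at least 2 on a ball $D$. Suppose that for each $x\in D$ some 2-dimensional space $K(x)\ni F(x)$ lies in $\Pi(\ell)$ for all active chords $\ell\ni x$. Then $f$ is classical on a smaller ball.*

*Proof.* Any two of the projective lines $K(x),K(y)$ meet: either $f(x)=f(y)$, or both lie in the projective plane $\Pi(xy)$. Pairwise intersecting lines are concurrent or coplanar. They are not coplanar, since $f(D)$ does not lie in a circle. So some $c\ne0$ lies in every $\Pi(\ell)$.

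Put $H=F\bmod c$. Projection from $[c]$ is at most two-to-one on $S^m\setminus[c]$. By the rank theorem, $[H]$ is therefore defined and has rank at least 2 on a smaller ball. It takes segments into lines. Applying (∗) modulo $H$ and polarizing gives
$$H_{uv}=a(u)H_v+a(v)H_u+e(u,v)H,$$
with a smooth 1-form $a$ and a symmetric tensor $e$.

For generic $u,v$, compare the coefficients of $H_v$ in $\partial_uH_{vv}=\partial_vH_{uv}$:
$$e(u,v)+a(u)a(v)=2a_u(v)-a_v(u).$$
The left side is symmetric, so $a$ is closed. Rescale $H$ so that $a=0$. Then $e=0$, and $H$ is affine. Thus $f$ is classical on this ball. ∎

**Proposition 2.** *If $f$ is smooth of rank at least 2 on a ball, then it is classical or quadratic on a smaller ball.*

*Proof.* **Step 1: a linear equation.** Use stereographic coordinates, so that $f$ takes values in $\mathbb R^m$. The third derivative of a unit-speed circle is parallel to the first. By the chain rule, wherever $f_v\neq0$,
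$$(f_{vvv}-3p(v)f_{vv})\wedge f_v=0,\qquad p(v)=\frac{\langle f_v,f_{vv}\rangle}{|f_v|^2}.$$

We claim that $p$ is linear in $v$; this divisibility was observed in [T1, T3]. The form $|f_v|^2$ is semidefinite of rank at least 2, so it is irreducible in $\mathbb R[v]$. By the displayed equation, it divides either $\langle f_v,f_{vv}\rangle$ or $f_{vv}\wedge f_v$. In the second case it divides
$$|f_{vv}\wedge f_v|^2=|f_v|^2|f_{vv}|^2-\langle f_v,f_{vv}\rangle^2.$$
So it divides $\langle f_v,f_{vv}\rangle$ in both cases, which proves the claim.

By (∗), $f_{vvv}=3p(v)f_{vv}+3b(v,v)f_v$ for a symmetric tensor $b$. The tensors $p$ and $b$ are smooth, being unique solutions of linear systems with smooth coefficients. The functions $1$ and $|f|^2/2$ satisfy the same equation, hence so does the null lift $(1,f,|f|^2/2)$. Consequently every smooth null lift satisfies an equation
$$F_{vvv}=3p(v)F_{vv}+3b(v,v)F_v+\gamma(v,v,v)F \tag{1}$$
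with smooth symmetric tensors $p,b,\gamma$. Replacing $F$ by $e^{-\phi}F$ replaces $p$ by $p-d\phi$. Polarizing (1) gives
$$F_{uvv}=p(u)F_{vv}+2p(v)F_{uv}+2b(u,v)F_v+b(v,v)F_u+\gamma(u,v,v)F. \tag{2}$$

**Step 2: integrability.** Put $g(u,v)=\langle F_u,F_v\rangle=-\langle F,F_{uv}\rangle$. This form is semidefinite of rank at least 2. Let $T$ be the span of $F$ and its first derivatives; then $T\perp F$. Set
$$\omega(u,v)=p_u(v)-p_v(u),\qquad s(u,v)=2b(u,v)+2p(u)p(v)-p_u(v)-p_v(u).$$
Subtract $\partial_v$ of (2) from $\partial_u$ of (1). Modulo $T$ this gives
$$\big(3p_u(v)-p_v(u)-2b(u,v)\big)F_{vv}+2\big(b(v,v)-p_v(v)\big)F_{uv}+p(v)F_{uvv}-p(u)F_{vvv}\equiv0 .$$
Substituting (1) and (2) again, we get
$$s(v,v)F_{uv}\equiv\big(s(u,v)-2\omega(u,v)\big)F_{vv}\pmod T.$$
Take the inner product with $F$:
$$s(v,v)\,g(u,v)=\big(s(u,v)-2\omega(u,v)\big)\,g(v,v).$$
Since $g(v,v)$ is irreducible in $\mathbb R[v]$, the tensor $s$ is a scalar multiple of $g$. It follows that $\omega=0$. We may therefore rescale $F$ so that $p=0$. For this lift $s=2b$, so $b=\beta g$ for a smooth function $\beta$.

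Restrict to a line with direction $v$, and abbreviate $g(v,v)$, $b(v,v)$, $\gamma(v,v,v)$ to $g,b,\gamma$. Differentiating $\langle F,F\rangle=0$ three times gives $\langle F,F'''\rangle=-\frac32g'$. So $g'=0$ by (1). Hence $\langle F',F''\rangle=0$ and
$$\langle F'',F''\rangle=-\langle F',F'''\rangle=-3bg.$$
One more differentiation gives $2\gamma g=3b'g$. Thus
$$b_v(v,v)=\beta_v\,g(v,v),\qquad \gamma(v,v,v)=\tfrac32\beta_v\,g(v,v). \tag{3}$$

**Step 3: the two cases.** If $\beta\equiv0$, then $F_{vvv}\equiv0$. So $F$ is a polynomial of degree at most 2, and $f$ is quadratic.

Otherwise, pass to a ball on which $\beta\ne0$. Compare $\partial_u$ of (1) with $\partial_v$ of (2) again, now modulo $\operatorname{span}(F,F_v)$. Using (3), we obtain
$$2\beta\big(g(v,v)F_{uv}-g(u,v)F_{vv}\big)+\tfrac12\beta_v\,g(v,v)F_u\in\operatorname{span}(F,F_v).$$
For $G=|\beta|^{1/4}F$ this reads
$$g(v,v)G_{uv}-g(u,v)G_{vv}\in\operatorname{span}(G,G_v).$$

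Suppose that $g(u,v)=0$ and that neither $u$ nor $v$ lies in $\ker g$. By symmetry,
$$G_{uv}\in\operatorname{span}(G,G_v)\cap\operatorname{span}(G,G_u)=\mathbb RG.$$
Such pairs are dense among all $g$-orthogonal pairs, since $\operatorname{rank}g\ge2$. A symmetric bilinear map vanishing on all $g$-orthogonal pairs is a multiple of $g$. Hence at each point there is a vector $N$ with
$$G_{uv}\equiv g(u,v)N\pmod{\mathbb RG}.$$
We have $N\notin\mathbb RG$, because $\langle G,G_{vv}\rangle\not\equiv0$. The space $\operatorname{span}(G,N)$ lies in $\Pi(\ell)$ for every chord through the point with direction outside $\ker g$. By continuity this holds for every active chord through the point. Lemma 1 now applies. ∎

## 3. From continuity to smoothness

The idea is that $f(x)$ is an intersection point of two circles, and each circle can be recovered from averages of $F$ along a line. For almost every direction, these averages are smoother than $F$.

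**Proposition 3.** *If $D$ is a ball and $f(D)$ does not lie in a circle, then $f$ is smooth of rank at least 2 on a smaller ball.*

*Proof.* Regard $S^m$ as the unit sphere in $\mathbb R^{m+1}$ and take $F=(1,f)$.

**Step 1: two circles cross.** We claim that some $x_0\in D$ lies on two active chords whose circles have different tangent lines at $f(x_0)$.

Suppose not. Every $x\in D$ lies on an active chord, and the circles of all such chords have a common projective tangent line $K(x)$ at $f(x)$. Fix an active chord $\ell$ with circle $C$, and a point $x$ with $f(x)\notin C$. The line $K(x)$ meets the plane $\Pi(\ell)$ in at most one point. For each $y\in\ell$, the lines $K(x)$ and $K(y)$ lie in the plane $\Pi(xy)$, so they meet. But $K(y)$ is the tangent to $C$ at $f(y)$. Thus infinitely many tangents to $C$ pass through one point, which is impossible.

Let $\theta_1,\theta_2\in S^{n-1}$ be the directions of the two chords. Write $\Pi(x,\theta)$ for the space attached to the chord through $x$ with direction $\theta$.

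Choose a linear projection $\mathbb R^{m+1}\to\mathbb R^2$ that keeps the two tangent directions independent, and apply the implicit function theorem to the projected arcs. It shows that a common point near $f(x_0)$ of two nearby circles, when it exists, is the value of a fixed smooth function $\Phi$ of the two circles. So there are a ball $D'\ni x_0$ and open neighbourhoods $\Theta_i$ of $\theta_i$ such that
$$f(x)=\Phi\big(\Pi(x,\theta),\Pi(x,\theta')\big)\qquad(x\in D',\ \theta\in\Theta_1,\ \theta'\in\Theta_2). \tag{4}$$
We may assume that the two circles in (4) are never tangent at $f(x)$.

**Step 2: bootstrap.** We show that $F\in H^s_{\rm loc}(D')$ with $s\ge0$ implies $F\in H^{s+1/2}_{\rm loc}(D')$.

Fix $x_1\in D'$ and $i\in\{1,2\}$. Since $f$ is nowhere locally constant, it is nonconstant on some chord of $D'$ through $x_1$ with direction $\vartheta_i\in\Theta_i$. Choose three points $x_1+t_j\vartheta_i$ of this chord with distinct images. Take smooth bump functions $\chi_j$ of integral 1 concentrated near $t_j$, and put
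$$A_j^\theta(x)=\int\chi_j(t)\,F(x+t\theta)\,dt\qquad(j=1,2,3).$$
For $(x,\theta)$ near $(x_1,\vartheta_i)$, these vectors form a basis of $\Pi(x,\theta)$. They involve $F$ only on a compact subset of $D'$. So we may replace $F$ in the integral by a cutoff $\tilde F\in H^s(\mathbb R^n)$.

The operator $\tilde F\mapsto A^\theta_j$ is the Fourier multiplier $\hat\chi_j(-\theta\cdot\xi)$. Since $\hat\chi_j$ decays rapidly,
$$\int_{S^{n-1}}|\hat\chi_j(-\theta\cdot\xi)|^2\,d\theta\le C(1+|\xi|)^{-1}.$$
By Plancherel and Fubini, $\int\|A_j^\theta\|^2_{H^{s+1/2}}\,d\theta<\infty$. So $A_j^\theta\in H^{s+1/2}$ for almost every $\theta$.

Fix one such direction near $\vartheta_1$ and one near $\vartheta_2$. By (4), near $x_1$ the map $f$ is a smooth function of six continuous vector functions of class $H^{s+1/2}$. For $\sigma>0$, the class $H^\sigma_{\rm loc}\cap C^0$ is preserved by composition with smooth functions (the Moser estimate; see [Ta, Ch. 13, §10]). This proves the implication.

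Starting from $s=0$, we conclude that $f$ is smooth on $D'$. At a point where $df\neq0$, choose $\theta\in\Theta_1$ and $\theta'\in\Theta_2$ outside $\ker df$. Their images under $df$ are nonzero tangent vectors to two non-tangent circles. So the rank is at least 2 at and near this point. ∎

## 4. Proof of Theorem A

Suppose that every ball is mapped into a circle. Overlapping balls give the same circle, since their intersection has infinite image. So $f(U)$ lies in a circle.

Otherwise, by Proposition 3, $f$ is smooth of rank at least 2 on some ball. We identify points of an affine chart with vectors in $\mathbb R^{n+1}$ and distinguish two cases.

**Case 1: $f$ is classical on some such ball.** Let $c,L$ be the corresponding data. The map $\bar L=L\bmod c$ has rank at least 3, since the image of the ball does not lie in a circle. Let $\Omega$ be the open set of points near which $f$ is classical with these data. It suffices to show that any ball $D$ meeting $\Omega$ lies in $\Omega$.

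Let $y\in D$ with $\bar Ly\ne0$. For $x$ in a dense open subset of $D\cap\Omega$, we have $f(x)\ne[c]$, and $\bar Lx,\bar Ly$ are independent. Then $f$ is nonconstant near $x$ on the chord $xy$, so
$$F(y)\in\Pi(xy)=\operatorname{span}(c,Lx,Ly).$$
Since $\operatorname{rank}\bar L\ge3$, these spaces intersect in $\operatorname{span}(c,Ly)$ as $x$ varies. Hence $D\subset\Omega$.

**Case 2: $f$ is classical on no such ball.** By Proposition 2, $f=[Q]$ is quadratic on such a ball $D_0$. Write $Q(x,u)$ for the polarization of $Q$, and put
$$\Pi_Q(x,u)=\operatorname{span}\big(Q(x),Q(x,u),Q(u)\big).$$
By Lemma 1, there are points $x,u_1,\dots,u_r\in D_0$ such that the spaces $\Pi_Q(x,u_i)$ have dimension 3 and their intersection is the line $\mathbb RQ(x)$. This is a Zariski open condition on $(x,u_1,\dots,u_r)$, so it holds generically.

Let $\Omega$ be the interior of the set where $F\wedge Q=0$, and let $D$ be a ball meeting $\Omega$. For generic $(y,u_1,\dots,u_r)\in D\times(D\cap\Omega)^r$ we have $\Pi(yu_i)=\Pi_Q(y,u_i)$, because $f=[Q]$ near $u_i$. Hence $F(y)\in\mathbb RQ(y)$. By continuity $D\subset\Omega$, and so $\Omega=U$. ∎

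## 5. Quadratic maps $\mathbb{RP}^n\to S^n$ and Theorem B

From now on $m=n$. Let $f$ be injective, continuous and non-classical, and let it take lines to circles. Its image is open by invariance of domain, so $f=[Q]$ by Theorem A. Write $Q=(Q_0,\dots,Q_{n+1})$ with $Q_0^2=\sum_{i\ge1}Q_i^2$.

If $Q_0$ were indefinite, each $Q_i$ would vanish on its real null cone and so be a multiple of $Q_0$. Then $f$ would be constant. Hence we may assume $Q_0\geq0$. The inequalities $Q_0\pm Q_i\ge0$ show that $Q(v+z)=Q(v)$ for $z\in\ker Q_0$. Injectivity forces $\ker Q_0=0$.

Thus $f$ extends to a **full** quadratic map. By this we mean a map $[Q]:\mathbb{RP}^n\to S^n$ with $Q_0$ positive definite whose image has nonempty interior.

A bilinear map $\varphi:A\times X\to\mathbb R^n$ of Euclidean spaces is *normed* if $|\varphi(a,x)|=|a||x|$. Its *size* is $[\dim A,\dim X,n]$. By the Hurwitz–Radon theorem, size $[k,M,M]$ occurs if and only if $k\le\rho(M)$; see [Sh]. Call a normed pairing **tight** if it is surjective and $\dim A+\dim X=n+1$.

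The linearity of the fibres and the normal form in the next lemma come from the theory of hidden pairings of Lam and Yiu [La, Yi]. We include a proof.

**Lemma 4.** *A full quadratic map $f$ is onto, and each fibre is a projective subspace $\mathbb P(W)$. Place the image of this fibre at $\infty$. Then there are a complement $X$ of $W$ and Euclidean norms on $W$ and $X$ such that*
$$f([a+x])=\frac{P(a,x)}{|x|^2},\qquad P(a,x)=\varphi(a,x)+B(x).$$
*Here $\varphi:W\times X\to\mathbb R^n$ is tight, $B$ is homogeneous quadratic, and for some quadratic form $q$*
$$\langle\varphi(a,x),B(x)\rangle=0,\qquad |B(x)|^2=q(x)|x|^2. \tag{5}$$
*In the inverted chart, the image of $df$ at $[a]\in\mathbb P(W)$ is $\varphi(a,X)$. If $\dim W=n$, then $f$ is classical.*

*Proof.* For $y$ in the unit sphere, the form $Q_0-\sum y_iQ_i$ is semidefinite. The fibre over $y$ is the projectivization of its kernel $W_y$. The determinant of this form vanishes on an open subset of $S^n$, hence on all of $S^n$. So $f$ is onto.

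In stereographic coordinates $f=P/R_1$, where $|P|^2=R_1R_2$, the forms $R_1,R_2$ are semidefinite, $R_1+R_2$ is definite, and $\ker R_1=W$. Let $X$ be the $R_2$-orthogonal complement of $W$. Define the norms and $q$ by
$$R_1=|x|^2,\qquad R_2=|a|^2+q(x).$$
Since $P$ vanishes on $W$, it has the stated form. Comparing degrees in $a$ in $|P|^2=R_1R_2$ shows that $\varphi$ is normed and gives (5).

Given $y\in\mathbb R^n$ and $t>0$, solve $\varphi(a_t,x_t)+B(x_t)=ty$ with $|x_t|=1$. As $t\to\infty$, a subsequence of $(a_t/t,x_t)$ converges to a solution of $\varphi(a,x)=y$. So $\varphi$ is tight.

In the inverted chart $f=P/R_2$, which gives the statement about $df$. Finally, if $\dim X=1$, then $f$ is a projective map to $\mathbb R^n$. It is classical with centre $\infty$. ∎

We call $d=\dim W$ the *size* of the fibre. For a tight pairing $\varphi:A\times X\to\mathbb R^n$ with $k=\dim A$, write $\varphi_a=\varphi(a,\cdot)$ and
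$$Y=\bigcap_{a\ne0}\varphi_a(X).$$
We say that $\varphi$ **splits over $A$** if, after orthogonal identifications $X=\mathbb R\oplus\mathbb R^{n-k}$ and $\mathbb R^n=A\oplus\mathbb R^{n-k}$,
$$\varphi\big(a,(t,w)\big)=\big(ta,\psi(a,w)\big) \tag{6}$$
with $\psi$ normed of size $[k,n-k,n-k]$. If $k<n$, this forces $k\le\rho(n-k)$.

**Lemma 5.** *If $k\ge2$ and $\dim Y\ge\dim X-1$, then $\varphi$ splits over $A$.*

*Proof.* If $\dim Y=\dim X$, the image of $\varphi$ is $Y\ne\mathbb R^n$. So $\dim Y=\dim X-1$ and $\dim Y^\perp=k$.

Let $\pi$ be the orthogonal projection onto $Y^\perp$. The maps $\pi\varphi_a$ with $a\ne0$ all have rank one. The nonzero members of a linear space of maps of rank at most one share either their image or their kernel. A common image contradicts the surjectivity of $\varphi$. So they have a common kernel $X_0$, a hyperplane of $X$, and $\varphi_a(X_0)=Y$.

If $\nu$ is a unit normal to $X_0$, then $a\mapsto\varphi(a,\nu)$ is an isometry from $A$ onto $Y^\perp$. This gives (6). ∎

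**Lemma 6.** *Let $\varphi:A\times X\to\mathbb R^n$ be tight, with $2\le k=\dim A\le n-1$.*

1. *The binomial coefficient $\binom{n-1}{k-1}$ is odd.*
2. *If no tight pairing into $\mathbb R^n$ has a factor of dimension strictly between $1$ and $k$, then $\varphi$ splits over $A$.*

*Proof.* For $y\in\mathbb R^n$, let $N_y\subset A$ be the kernel of the semidefinite form $|a|^2|y|^2-|\varphi_a^Ty|^2$. A nonzero $a$ lies in $N_y$ exactly when $y\in\varphi_a(X)$. So $N_y\ne0$.

(1) The pairing induces a map $\mathbb P(A)\times\mathbb P(X)\to\mathbb{RP}^{n-1}$ between manifolds of equal dimension. Its fibre over $[y]$ is homeomorphic to $\mathbb P(N_y)$, so a regular value has exactly one preimage. The degree modulo 2 is therefore 1. The generator of $H^1(\mathbb{RP}^{n-1};\mathbb Z/2)$ pulls back to the sum of the two generators, so this degree is also $\binom{n-1}{k-1}$.

(2) The Hopf map $[a+x]\mapsto\varphi(a,x)/|a|^2$ is a full quadratic map. Its fibre over $y$ is the projectivization of $\{a+\varphi_a^Ty:a\in N_y\}$. By Lemma 4, some tight pairing has a factor of dimension $\dim N_y$. Hence $\dim N_y\in\{1,k\}$, and the value $k$ occurs exactly for $y\in Y$.

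The spaces $Z_a=\varphi_a(X)\cap Y^\perp$ form a vector bundle of rank $e=\dim X-\dim Y$ over $\mathbb P(A)$. Each nonzero vector of $Y^\perp$ lies in exactly one of them. So the projectivized bundle maps bijectively, hence homeomorphically, onto $\mathbb P(Y^\perp)$. We obtain a fibre bundle $\mathbb P(Y^\perp)\to\mathbb P(A)$ whose fibres are projective subspaces of dimension $e-1$.

Suppose $e\ge2$. The fibres are connected, so the bundle projection is onto on fundamental groups. But $\pi_1(\mathbb P(Y^\perp))$ is generated by a projective line inside a fibre, so the induced map is trivial. This contradicts $\pi_1(\mathbb P(A))\ne1$. Thus $e\le1$, and Lemma 5 applies. ∎

### Proof of Theorem B

Suppose that $n$ is not rigid. Then there is a non-classical full quadratic map $f$. Since $\mathbb{RP}^n$ is not homeomorphic to $S^n$, some fibre has size $d\ge2$. By Lemma 4, $d\le n-1$, and there is a tight pairing with a factor of dimension $d$.

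Let $k\ge2$ be the least dimension, other than 1, of a factor of a tight pairing into $\mathbb R^n$. Then $k\le n-1$. By Lemma 6(2) the corresponding pairing splits, so $k\le\rho(n-k)$.

Conversely, let $n=k+M$ with $2\le k\le\rho(M)$, and let $\psi$ be normed of size $[k,M,M]$. Then
$$f(a,w)=\frac{\big(a,\psi(a,w)\big)}{|a|^2}$$
is a diffeomorphism of $(\mathbb R^k\setminus0)\times\mathbb R^M$ onto itself. It is the Hopf map of (6) in the chart $t=1$, so it is quadratic and takes lines to circles.

If it were classical, its centre would lie in $\Pi(\ell)$ for every active segment $\ell$. For fixed $a$, the map is affine and injective in $w$, and $M\ge2$. So the image circles include all straight lines of an affine plane. The only point common to their spaces $\Pi(\ell)$ is $\infty$. Hence the centre would be $\infty$, and all image circles would be straight lines. But on $w=0$ the map is the inversion of $\mathbb R^k$ with $k\geq 2$, a contradiction. ∎

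The numerical consequences stated in Section 1 follow at once.

* Take $k=2$ for even $n\ge4$, and $k=3$ for $n\equiv3\pmod4$ with $n\ge7$.
* Take $k=5$ for $n\equiv5\pmod8$ with $n\ge13$, and $k=9$ for $n\equiv9\pmod{16}$ with $n\ge25$.
* If $2^j\mid n-1$ and $2\le k\le2^j$, then $\rho(n-k)=\rho(k-1)<k$. So $2^j+1$ is rigid.
* By the same observation, a non-rigid $n\equiv1\pmod{16}$ needs $k\ge17$, and hence $256\mid M$. This first happens at $n=17+256$.

## 6. Proof of Theorem C

Extend $f$ to a full quadratic map. We first find a fibre whose pairing splits.

**Lemma 7.** *If $n$ is even, a full quadratic map has a fibre $\mathbb P(W)$ of size $d\ge2$ whose pairing splits over $W$.*

*Proof.* The Jacobian of $f$ is a section of a line bundle that is nontrivial on every projective line, because $\mathbb{RP}^n$ is non-orientable and $S^n$ is orientable. So the critical set meets every line. Being semialgebraic, it has dimension at least $n-1$.

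By Lemma 4, the critical set is the union of the fibres of size at least 2. Hence, for some $d\ge2$, the semialgebraic set $\{y:\dim W_y=d\}$ contains a smooth submanifold $\Sigma$ of dimension $n-d$.

Over $\Sigma$, the spaces $W_y$ are the kernels of a smooth family of forms of constant rank, so they form a smooth vector bundle. Fix $y\in\Sigma$. Through every point of $\mathbb P(W_y)$ there is a smooth local section of $f$ over $\Sigma$. So the image of $df$ at that point contains $T_y\Sigma$. By Lemma 4, $\dim Y\ge n-d=\dim X-1$. Apply Lemma 5. ∎

Since $f$ is not classical, this fibre has $d<n$ and $d\le\rho(n-d)$. For $n=4,6,8$ the possibilities are
$$(n,d)=(4,2),\ (6,2),\ (8,2),\ (8,4).$$

For $n=7$, take any fibre of size $d\ge2$. By Lemma 6(1), $d=3$ or $d=5$, and no tight pairing into $\mathbb R^7$ has a 2-dimensional factor. By Lemma 6(2), the pairing of the fibre splits over its 3-dimensional factor.

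We use the notation of Lemma 4 for the chosen fibre. We also use the following standard consequence of the Hurwitz–Radon theory [Sh]. Up to isometries of the three spaces, normed pairings of sizes $[2,M,M]$, $[3,4,4]$, $[4,4,4]$ and $[8,8,8]$ are unique. They are given by complex scalar multiplication and by quaternion and octonion multiplication.

### 6.1. The cases $(n,d)=(4,2),(7,3),(7,5),(8,4)$

Let $\mathbb K=\mathbb C$ if $n=4$, and $\mathbb K=\mathbb H$ otherwise. Let $\mathbb D=\mathbb K\oplus\mathbb K$ be its Cayley–Dickson double, with conjugation $z\mapsto z^*$. For real $t$ we have $(u,0)(t,w)=(tu,wu)$.

So the split pairing (6) is the product $uz$ in $\mathbb D$, where $z\in\mathbb R\oplus\mathbb K$. Here $u\in\mathbb K$ if $n=4,8$. If $n=7$, then $u\in\operatorname{Im}\mathbb H$, and the values lie in $\operatorname{Im}\mathbb O$.

Complexify, extending inner products bilinearly and $*$ linearly. Let $x\in X_{\mathbb C}$ be a generic point of the irreducible cone $|x|^2=0$. By (5), $\varphi(W_{\mathbb C},x)$ and $B(x)$ span a totally isotropic subspace of $\mathbb C^n$. On the other hand, $\varphi(W_{\mathbb C},x)$ already has the maximal possible dimension $\lfloor n/2\rfloor$:

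* If $d\ne5$, then $x=(t,w)$ with $t\neq0$, and the dimension is $d=\lfloor n/2\rfloor$.
* If $d=5$, then $x$ is a rank-one element of $\mathbb H_{\mathbb C}\cong M_2(\mathbb C)$. The space is $\mathbb Cx\oplus\mathbb H_{\mathbb C}x$, of dimension 3.

Hence $P(a,x)\in\varphi(W_{\mathbb C},x)$ for all $a$.

If $d\ne5$, this says that $P=ux$ for some $u$, so $Px^*=0$ on the cone. Therefore $Px^*=|x|^2L$ identically, with $L$ real-linear in $(a,x)$. Thus $P=Lx$ and $f^*=x^{-1}L^*$. (This division on the null cone follows [T1].)

If $d=5$, the same argument on the other side gives $P=xL$ and $f=(x^*)^{-1}L$.

Conjugation is a Möbius transformation, so $f$ has the required form in all four cases. For $n=7$ the values are imaginary, which is the condition $\langle\alpha,\beta\rangle\equiv0$.

### 6.2. The cases $(n,d)=(6,2),(8,2)$

Put $N=n/2$. Now $W=\mathbb C$, $X=\mathbb R\oplus\mathbb C^{N-1}\subset\mathbb C^N$, and $\varphi(a,x)=ax$. Write $y\cdot z=\sum y_jz_j$. By (5), $B\cdot\bar x=0$ and $B\cdot\bar B=q|x|^2$.

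Let $R$ be the ring of complex-valued polynomials on the real space $X$, modulo $|x|^2$. It is a graded unique factorization domain, because the quadric has rank at least 5 [Ha, Ex. II.6.5]. In $R$ we have
$$x\cdot\bar x=x\cdot\bar B=B\cdot\bar x=B\cdot\bar B=0. \tag{7}$$

We use the following property of the Koszul complex [Ei, Thm. 17.4].

> **(K)** If the ideal $(x_1,\dots,x_N)$ has height at least 2 in a Cohen–Macaulay ring, then $x\wedge B=0$ in that ring implies that $B$ is a multiple of $x$.

The zero set of $x_1,\dots,x_N$ in $X_{\mathbb C}$ has dimension $N-1$. So (K) applies to $R$, which has dimension $2N-2$. For $N=4$ it also applies to the 5-dimensional complete intersection $R/(\lambda)$, for any nonzero homogeneous $\lambda$ of positive degree.

Put $\sigma=x\wedge B\in\Lambda^2R^N$.

**The complex case: $\sigma=0$.** By (K), $B=h(x)x+|x|^2e$ with $h$ a complex-valued linear form and $e$ constant. So $f-e=\gamma x/|x|^2$, where $\gamma=a+h(x)$. Inversion turns this into
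$$\frac{\gamma x}{|\gamma|^2}=\bar\gamma^{-1}x. \tag{8}$$
This has the required form. For $n=8$, regard $\mathbb C^4$ as $\mathbb H^2$.

Now let $\sigma\neq0$. Over the fraction field of $R$, the planes $\operatorname{span}(x,B)$ and $\operatorname{span}(\bar x,\bar B)$ annihilate each other, by (7). This is impossible for $N=3$, so dimension 6 is done.

For $N=4$, each plane is the annihilator of the other. Hence $\sigma=r\,{\star}\bar\sigma$, where $\star$ is the complex-linear Hodge star on $\Lambda^2\mathbb C^4$. Here $r=\lambda/\mu$, with $\lambda,\mu\in R$ coprime and homogeneous of the same degree.

**The quaternionic case: $r$ is not constant.** Then $\deg\lambda\ge1$, and $\lambda$ divides $\sigma$. By (K) in $R/(\lambda)$,
$$B=hx+\lambda B_1\quad\text{in }R,$$
with $h$ linear and $B_1$ homogeneous of degree $2-\deg\lambda$. We have $B_1\neq0$ because $\sigma\ne0$, and $B_1\cdot\bar x=0$ in $R$ by (7). So $B_1$ is not constant. Hence $\lambda$ and $B_1$ are linear.

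As a polynomial, $B_1\cdot\bar x$ is a constant multiple of $|x|^2$. After moving a constant multiple of $x$ from $B_1$ into the term $hx$, we may assume $B_1\cdot\bar x\equiv0$. The linear forms $\bar x_j$ are independent, so $B_1=\Omega\bar x$ for a constant skew-symmetric matrix $\Omega\neq0$.

Now $B\cdot\bar B=0$ in $R$ shows that $|\Omega\bar x|^2$ is a constant multiple of $|x|^2$ on $X$. The same holds on $\mathbb C^4$, since every vector is a complex multiple of a vector of $X$. After rescaling $\lambda$, the matrix $\Omega$ is unitary.

Then $Jx=\Omega\bar x$ is an antilinear isometry with $J^2=-1$. It identifies $\mathbb C^4$ with the left module $\mathbb H^2$. We obtain $P=\gamma x+|x|^2e$ with the quaternion $\gamma=a+h(x)+\lambda(x)J$. Formula (8) again gives the required form.

**The octonionic case: $r$ is constant.** Put $\tau\eta=r\,{\star}\bar\eta$ for $\eta\in\Lambda^2\mathbb C^4$. From $\tau\sigma=\sigma$ and $\tau^2=|r|^2$ we get $|r|=1$. So $\tau$ is an antilinear isometric involution, and $\Lambda_-=\ker(\tau+1)$ has real dimension 6. For $x,y\in\mathbb C^4$ define
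$$\chi_x(y)=\Big(y\cdot\bar x,\ \frac{x\wedge y-\tau(x\wedge y)}{\sqrt2}\Big)\in\mathbb C\oplus\Lambda_-\cong\mathbb R^8 .$$
A decomposable $\eta$ is Hermitian-orthogonal to $\tau\eta$, because $\eta\wedge\eta=0$. Hence
$$|\chi_x(y)|^2=|y\cdot\bar x|^2+|x\wedge y|^2=|x|^2|y|^2 .$$
So $(x,z)\mapsto\chi_x^Tz$ is a normed pairing of size $[8,8,8]$. It is octonion multiplication up to isometries.

We have $P\cdot\bar x=a|x|^2$ and $x\wedge P=x\wedge B$, and $\sigma=\tau\sigma$ in $R$. It follows that $\chi_x(P)=|x|^2L$ with $L$ real-linear in $(a,x)$. Therefore $P=\chi_x^TL$. In octonionic coordinates,
$$f=\frac{xL}{|x|^2}=(x^*)^{-1}L .$$
This completes the proof of Theorem C. ∎

**Remark.** In non-rigid dimensions $n\ge10$, and for $n\ne m$, Theorem A identifies the remaining maps as the quadratic ones, but we do not list these explicitly. Every normed pairing has a quadratic Hopf map, so a list for all $n$ and $m$ would include a solution of Hurwitz's problem on sums of squares.
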